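\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{result}[thm]{Result}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{exmpl}[thm]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\levi}{\mathfrak{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\er}{\operatorname{Re}}
\newcommand{\mi}{\operatorname{Im}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[2]{\par\smallskip\noindent{\bf Step~#1.} {\em #2}\par\noindent}

\begin{document}
\title{Bumping to type at pseudoconvex boundary points}
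\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At every finite-type point of a smooth pseudoconvex boundary, we construct a bumping of the form $\{\er W+G(z)<0\}$ whose order of contact is the lowest possible along every complex curve. In $\C^3$ the contact is optimal up to a constant factor. This removes the hypothesis of almost $h$-extendibility, and the side conditions, from a theorem of Bharali. In higher dimensions the contact is optimal up to a power of a logarithm. Some loss is unavoidable: we construct a real-algebraic domain in $\C^{19}$ that cannot be bumped exactly to its type at one boundary point. That point is not a holomorphic peak point either.
\end{abstract}
\maketitle

\section{Introduction}

Many constructions at a boundary point $\zeta$ of a pseudoconvex domain $\Omega$ begin by pushing $\partial\Omega$ outwards everywhere near $\zeta$ except at $\zeta$ itself. As in \cite{Bh}, a {\em local bumping} is given by a $\mathcal C^2$ plurisubharmonic function $\rho$ near $\zeta$ such that $\rho(\zeta)=0$, $d\rho(\zeta)\ne0$, and $\rho<0$ on $\overline\Omega\setminus\{\zeta\}$. One wants $\rho$ to have a simple form, and $\rho|_{\partial\Omega}$ to vanish to the lowest possible order in each complex-tangential direction. In particular, if $\Delta$ is the D'Angelo type \cite{DA} at $\zeta$, one hopes for
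\begin{equation}\label{E:totype}
\rho(p)\le -c\|p-\zeta\|^{\Delta}\qquad\text{for $p\in\partial\Omega$ near $\zeta$}.
\end{equation}

Bumpings of optimal order were constructed by Forn{\ae}ss--Sibony \cite{FSi} in $\C^2$. In higher dimensions they are due to Noell \cite{No} for homogeneous leading terms that are harmonic along no line, and to Yu \cite{Yu} and Diederich--Herbort \cite{DH} at $h$-extendible points. Diederich--Forn{\ae}ss \cite{DF79} bump every bounded pseudoconvex domain with real-analytic boundary, but to an order that may far exceed $\Delta$.

Building on \cite{BS}, Bharali \cite{Bh} treated the {\em almost $h$-extendible} points in $\C^3$. At such points the leading polynomial in the Catlin normal form may be harmonic along finitely many curves. The rest of its Levi-degeneracy set must contain no complex curve, and must be separated from those curves by a wedge. Simple domains violate this condition.

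\begin{exmpl}\label{Ex}
Let $U(t)=|t|^8+\frac{15}{7}|t|^2\er t^6$, let $f=z_1z_2(z_1^2-z_2^3)$, and let
\[
\Omega=\{\er w+U(f(z))+\|z\|^{100}<0\}.
\]
The leading polynomial $U(z_1^3z_2)$ is harmonic along every level curve of $z_1^3z_2$.
\end{exmpl}

The general problem of bumping to the type in every direction is formulated by Simon--Stens{\o}nes \cite{SS}, who refute a natural approach through Newton diagrams; see also \cite{Si}. Grundmeier--Simon--Stens{\o}nes \cite{GSS} use the algorithm of Forn{\ae}ss--Stens{\o}nes \cite{FSt} to describe bumped domains for real-analytic boundaries in $\C^3$. Their goal was a sup-norm estimate for $\overline\partial$, which Du \cite{Du} has since disproved. We use no result from \cite{GSS}.

Here we treat all smooth finite-type points in all dimensions. We show that \eqref{E:totype}, with its refinement along curves, always holds in $\C^3$, always holds up to a logarithmic factor, and can fail without that factor.

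\section{Statement of results}

Let $\Omega\subset\C^{n+1}$, $n\ge2$, be pseudoconvex with $\mathcal C^\infty$ boundary, of finite type $\Delta$ at $\zeta$. Fix an integer $M>\Delta$. Taking normal coordinates \cite[\S4.2]{BER} for a sufficiently high jet of $\partial\Omega$, we may assume that $\zeta=0$ and that, locally,
\begin{equation}\label{E:normal}
\Omega=\{\er w+F(z,\mi w)<0\},\qquad F(z,v)=\vp(z)+v\psi(z)+O(v^2),
\end{equation}
where the Taylor polynomials $\vp_M,\psi_M$ of degree $M$ have no pluriharmonic terms. By a {\em curve germ} we mean a nonconstant holomorphic germ $\gamma:(\C,0)\to(\C^n,0)$. By the definition of type,
\begin{equation}\label{E:type}
\ord(\vp\circ\gamma)=\ord(\vp_M\circ\gamma)\le\Delta\ord\gamma .
\end{equation}
The symbols $\lesssim$ and $\asymp$ denote inequalities up to positive constants near the origin. The following object records all the orders in \eqref{E:type} at once.

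\begin{defn}
A {\em gauge} is a continuous semialgebraic function $N$ near $0\in\C^n$ such that $|\vp|\lesssim N$, $\|z\|^\Delta\lesssim N\lesssim\|z\|^2$, and $N(\gamma(t))\asymp|t|^{\ord(\vp\circ\gamma)}$ for every curve germ $\gamma$.
\end{defn}

In Example~\ref{Ex} one can take $N=|f|^8+\|z\|^{100}$.

\begin{thm}\label{T:main}
Every pair $(\Omega,\zeta)$ as above has a gauge $N$, and the following hold.
\begin{enumerate}
\item[1)] For every local bumping $\rho$ and every curve germ $\gamma$, the mean of $|\rho|$ over the boundary points $(-\vp(\gamma(t)),\gamma(t))$, $|t|=r$, is $O(N(\gamma(r)))$. For some $\gamma$ we have $N\circ\gamma\asymp\|\gamma\|^\Delta$.
\item[2)] There are $C,K_0>0$ and a plurisubharmonic $G\in\mathcal C^\infty(\C^n\setminus\{0\})\cap\mathcal C^2(\C^n)$ with
\[
\vp-G\asymp N\,(\log(1/N))^{-C}
\]
such that, with $W=w+K_0w^2$, the function $\rho=\er W+G(z)$ is a local bumping and
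\begin{equation}\label{E:gap}
\rho\le-(\mi w)^2-\tfrac12(\vp-G)(z)\qquad\text{on $\overline\Omega$ near $0$}.
\end{equation}
\item[3)] If $\Omega\subset\C^3$, there are holomorphic polynomials $f_1,\dots,f_q$ and a plurisubharmonic $G\in\mathcal C^\infty(\C^2\setminus\{0\})\cap\mathcal C^{1,1}(\C^2)$ such that \eqref{E:gap} holds and
\[
\vp-G\asymp N\asymp|f_1|^2+\dots+|f_q|^2 .
\]
If the Levi form vanishes at $\zeta$, then $G\in\mathcal C^2(\C^2)$.
\end{enumerate}
\end{thm}

\begin{remark}
Part 1) says that the orders of contact in 2) and 3) cannot be lowered. In $\C^3$, the Levi form vanishes at every finite-type point that is not $h$-extendible. So Part 3) provides the bumping of \cite{Bh}, with the same regularity, at all such points. It needs neither almost $h$-extendibility nor condition $(**)$ of that paper. We do not obtain an analogue of the wedge-by-wedge formula for $G$ in \cite{Bh}. The two-sided estimate takes its place.
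\end{remark}

Part 3) does not extend to all dimensions, even in the weaker form \eqref{E:totype}.

\begin{thm}\label{T:counter}
There are a bounded pseudoconvex domain $\Omega\subset\C^{19}$, with smooth boundary given by a polynomial equation, and a point $\zeta\in\partial\Omega$ of finite type such that:
\begin{enumerate}
\item[1)] no local bumping at $\zeta$ satisfies \eqref{E:totype};
\item[2)] there is no local holomorphic peak function at $\zeta$, and $\Omega$ is not complete for the Carath\'eodory distance.
\end{enumerate}
\end{thm}

\begin{remark}
Smooth examples of infinite type were known for the two assertions in 2); see \cite{Yu2} and \cite{Ed}. Edigarian \cite{Ed} also proves that bounded pseudoconvex domains of finite type are Kobayashi complete. We leave open whether \eqref{E:totype} can fail in dimensions $4$ to $18$.
\end{remark}

The proof of Theorem~\ref{T:main} has three steps.
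\begin{itemize}
\item {\em Step 1.} After blowing up, $\vp$ is locally, to leading order, a subharmonic polynomial in a single holomorphic function. This yields $N$ (Section~\ref{S:gauge}).
\item {\em Step 2.} On each shell $N\asymp\delta$ we bump $\vp$ near the strata of the exceptional divisor, and glue. The gluing is the source of the logarithm (Section~\ref{S:key}).
\item {\em Step 3.} We smooth these functions and combine the shells (Section~\ref{S:main}).
\end{itemize}
Theorem~\ref{T:counter} is proved in Section~\ref{S:counter}.

\section{Technical preliminaries}

We write $\levi u(V)$ for the Levi form. We use Hironaka's theorems \cite{Hi} and the basic properties of semialgebraic sets \cite{BCR}, including the following.

\begin{result}[\S2.6, \cite{BCR}]\label{R:sa}
A positive semialgebraic function of $R$ lies between $R^{-C}$ and $R^C$ for some $C$ and all large $R$. If $f,g$ are continuous and semialgebraic on a compact set and $f^{-1}(0)\subset g^{-1}(0)$, then $|g|^C\lesssim|f|$ for some $C$.
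\end{result}

\begin{result}[Diederich--Forn{\ae}ss \cite{DF78}]\label{R:DF}
Suppose a real-analytic pseudoconvex hypersurface contains a nonempty real-analytic submanifold that has, at each point, a nonzero complex tangent vector in the null space of the Levi form. Then the hypersurface contains a germ of a complex curve.
\end{result}

\begin{result}[Theorem 12.1, \cite{Li}]\label{R:Lip}
Let $X\to\C^2$ be a composition of point blow-ups over $0$. A line bundle on $X$ of nonnegative degree on each exceptional curve is generated by global sections along the exceptional divisor.
\end{result}

Part (c) of the next lemma is essentially due to Forn{\ae}ss--Sibony \cite{FSi}.

\begin{lem}\label{L:psc}
\begin{enumerate}
\item[(a)] There is $C_0$ such that, for $s>0$, the function $\vp^s=s(e^{\vp/s}-1)+C_0s\|z\|^2$ is plurisubharmonic on $\{|\vp|<s\}$. There, $|\vp^s-\vp|\le\vp^2/s+C_0s\|z\|^2$.
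\item[(b)] If holomorphic maps $\gamma_j$ tend to $0$, $\delta_j\downarrow0$, and $\vp\circ\gamma_j/\delta_j\to Q$, all locally uniformly, then $Q$ is plurisubharmonic.
\item[(c)] For every curve germ $\gamma$, $2\ord(\psi\circ\gamma)>\ord(\vp\circ\gamma)$.
\end{enumerate}
\end{lem}
\begin{proof}
A complex tangent vector $(V_0,V)$ to $\partial\Omega$ has $|V_0|\le2|\partial_zF(V)|$. So pseudoconvexity gives
\begin{equation}\label{E:levi}
\levi_zF(V)\ge-C|\partial_zF(V)|\,\|V\|.
\end{equation}
At $v=0$ we get $\levi\vp(V)+|\partial\vp(V)|^2/s\ge-C^2s\|V\|^2/4$, which proves (a). For (b), take $s=L\delta_j$, let $j\to\infty$, and then let $L\to\infty$.

Suppose that $l=\ord(\psi\circ\gamma)\le\frac12\ord(\vp\circ\gamma)$. By \eqref{E:type}, the leading part $\psi_l$ of $\psi\circ\gamma$ comes from $\psi_M$, so it is not harmonic. Put $\tilde F(t,v)=F(\gamma(t),v)$. For $|t|=\eps$ and $v=\pm\eps^{l-1/2}$,
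\[
\tilde F_{t\bar t}=v(\psi_l)_{t\bar t}+O(\eps^{2l-2}),\qquad \tilde F_t=O(\eps^{2l-3/2}).
\]
For a suitable sign and argument of $t$, the first quantity is at most $-c\eps^{2l-5/2}$. This contradicts \eqref{E:levi}.
\end{proof}

The next lemma extends \cite[Theorem 3]{BS}.

\begin{lem}\label{L:mono}
Let $0\ne b\in\mathbb Z^m$. Let $Q=\sum_{\alpha\neq0,b} c_\alpha y^\alpha\bar y^{b-\alpha}$ be a nonzero Laurent polynomial that is plurisubharmonic on $(\C^*)^m$. Then $b=2ke$ with $e$ primitive and $k\geq1$, and $Q=U(y^e)$, where $U(t)=\sum_{l\ne0,2k}u_lt^l\bar t^{2k-l}$ is subharmonic and $u_k>0$.
\end{lem}
\begin{proof}
If $\lambda\in\mathbb Z^m$ and $\lambda\cdot b=0$, then $\tau\mapsto Q(\tau^{\lambda_1}y_1,\dots,\tau^{\lambda_m}y_m)$ is bounded and subharmonic on $\C^*$, hence constant. So $\lambda\cdot\alpha=0$ whenever $c_\alpha\ne0$. Thus every such $\alpha$ is a multiple of the primitive vector $e$ in the direction of $b$, and $Q=U(y^e)$. Since $U_{t\bar t}$ is nonnegative and not identically zero, its circular mean is positive. Hence the degree of $U$ is even and $u_k>0$.
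\end{proof}

Our last lemma is a quantitative form of the stratification argument of Diederich--Forn{\ae}ss \cite{DF79} and Catlin \cite{Ca}.

\begin{lem}\label{L:approx}
Let $Y\subset\C^m$ be a smooth closed algebraic subvariety. Let $H$ be a real polynomial that is plurisubharmonic on $Y$ and harmonic along no germ of a complex curve in $Y$. Let $\chi\in\mathcal C^2(\C^m)$ be semialgebraic. There is $C$ such that, for all large $R$, there are $K\in[0,R^C]$ and a plurisubharmonic function $u$ on $\{\|\xi\|<R,\ \dist(\xi,Y)<R^{-C}\}$ with $|u-KH-\chi|\le1/R$.
\end{lem}
\begin{proof}
For a nonempty real algebraic set $V\subset Y$, let $p_V$ be the sum of the squares of generators of its real ideal. On $V$ we have $\levi p_V\ge0$. At nonsingular points the kernel of $\levi p_V$ is the complex tangent space of $V$.

The semialgebraic subset of $V$ where $\levi(H+p_V)|_{TY}$ is degenerate has dimension less than $\dim V$. Otherwise it contains an open piece $S$ of the nonsingular locus. Apply Result~\ref{R:DF} to the hypersurface $\{\er w+H=0\}\subset\C\times Y$ and its part lying over $S$. This gives a curve in $Y$ along which $H$ is harmonic, contrary to hypothesis. Hence there are real algebraic sets $Y=V_0\supset\dots\supset V_{s+1}=\varnothing$ such that $\levi(H+p_{V_i})|_{TY}>0$ on $V_i\setminus V_{i+1}$.

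Fix a semialgebraic $\vartheta\in\mathcal C^2(\R)$ that equals $t$ for $t\le1$ and is constant for $t\ge2$. The function $p_{i,\eta}=\eta\vartheta(p_{V_i}/\eta)$ is $O(\eta)$ and equals $p_{V_i}$ near $V_i$. Work in the closed ball of radius $R$. Put $u_{s+1}=\chi$ and
\[
u_i=u_{i+1}+A_i(H+p_{i,\eta_i}).
\]
If $\levi u_{i+1}|_{TY}>0$ on $V_{i+1}$, then by compactness $\levi u_i|_{TY}>0$ on $V_i$ for large $A_i$, whatever $\eta_i$ is. Finally, for large $A$, the function $u=u_0+Ap_{0,\eta}$ has positive definite Levi form at the points of $Y$. It therefore does so within some distance $\eps$ of $Y$. With $K=\sum A_i$ and small $\eta,\eta_i$, we have $|u-KH-\chi|\le1/R$.

These functions form one semialgebraic family. So the supremum of the $\eps\le1$ that can be achieved with $K\le1/\eps$ is a positive semialgebraic function of $R$. Now apply Result~\ref{R:sa}.
\end{proof}

\section{Blowing up: leading terms and the gauge}\label{S:gauge}

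Let $\mathfrak m=(z_1,\dots,z_n)$. By a {\em resolution} we mean the blow-up $\pi:X\to\C^n$ of an ideal with zero set $\{0\}$, such that $X$ is smooth, $\mathfrak m\OO_X$ is locally principal, and $D=\pi^{-1}(0)=\bigcup D_j$ has simple normal crossings. Any two resolutions are dominated by a third. Every ideal with zero set $\{0\}$ becomes locally principal on some resolution. We identify functions on $\C^n$ with their pull-backs.

At $x\in D$, let $y=(y_j)$ be local equations of the components of $D$ through $x$, and write $\|z\|\asymp|y^\mu|$. Applying \eqref{E:type} to curves transverse to $D_j$ shows that
\begin{equation}\label{E:ordD}
\text{$\vp_M$ vanishes along $D_j$ to order at most $\Delta\mu_j$.}
\end{equation}

\begin{prop}\label{P:res}
There is a resolution such that, at every $x\in D$,
\begin{equation}\label{E:lead}
\vp_M=U_x(h)+o(|h|^{2k}).
\end{equation}
Here $h=y^e$, the vector $e$ is primitive with positive entries, and $U_x$ is a homogeneous subharmonic polynomial of degree $2k$ without harmonic terms. The coefficient $c_x$ of $|t|^{2k}$ in $U_x$ is positive.
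\end{prop}
\begin{proof}
Call $x$ {\em good} if, for some $b$, the function $\vp_M$ is $O(|y^b|)$ but not $o(|y^b|)$ at $x$.

\step{1}{Properties of good points}
At a good point, each monomial in the Taylor series of $\vp_M$ has degree at least $b_j$ in $(y_j,\bar y_j)$. So $\vp_M=Q+o(|y^b|)$ with $Q=\sum c_\alpha y^\alpha\bar y^{b-\alpha}\ne0$, and $b_j>0$ is the order of $\vp_M$ along $D_j$. By \eqref{E:ordD}, $\vp-\vp_M=o(|y^b|)$. Thus $Q$ is plurisubharmonic by Lemma~\ref{L:psc}(b). It has no pluriharmonic terms, since $\vp_M$ has none and $\pi(x)=0$. Lemma~\ref{L:mono} now gives \eqref{E:lead}.

Near $x$ we have $|\vp_M-U_x(h)|\le\frac12c_x|h|^{2k}$. At nearby points of $D$, and at points over $x$ in a higher resolution, $h$ vanishes and is a monomial times a unit. Being an open map, it takes all arguments near such a point. So all these points are good.

\step{2}{Some resolution has only good points}
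We use Zariski's compactness argument. If the claim fails, the sets of bad points form an inverse system of nonempty compact sets. So there is a compatible family $(x_X)$ of bad points. The union $\OO$ of the local rings $\OO_{X,x_X}$ is a local domain with residue field $\C$. An ideal of $\OO$ that is generated by polynomials and contains a power of $\mathfrak m$ is principal, and so is generated by one of the given generators.

Let $\mathfrak a=\mathfrak m^{M+1}\OO$. Let $E_1$ be the space of holomorphic polynomials of degree at most $M$ that vanish at $0$. As long as $E_i\not\subset\mathfrak a$, choose a generator $f_i\in E_i$ of $E_i\OO+\mathfrak a$. Let $E_{i+1}$ be the hyperplane of those $f\in E_i$ for which $f/f_i$ is not a unit. This process stops, and on a high enough resolution
\[
\vp_M=\sum c_{il}f_i\bar f_l+O(\|z\|^{M+1})\qquad\text{at $x_X$},
\]
where the $f_i$ are {\em distinct} monomials in $y$ times units. By \eqref{E:ordD}, some $c_{il}\ne0$. On a higher resolution, one of the products $f_if_l$ with $c_{il}\neq0$ divides all the others. Write it as $y^b$ times a unit. The sum is then $O(|y^b|)$, and it is not $o(|y^b|)$ because distinct monomials cannot cancel. By \eqref{E:ordD}, $b\le\Delta\mu$, so the remainder is $o(|y^b|)$. Thus $x_X$ is good, a contradiction.
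\end{proof}

Fix this resolution, and let $X_0$ be the preimage of a small closed ball. We may multiply $h$ by a unit, rescaling $U_x$ accordingly. At $x'\in D$ near $x$ we may then use a root $h^{1/d}$ in place of $h$, and \eqref{E:lead} gives
\begin{equation}\label{E:cont}
\sup_{|t|=1}|U_{x'}(t)-U_x(t^d)|\longrightarrow0\qquad\text{as $x'\to x$}.
\end{equation}

Let $2a_j$ be the order of $\vp_M$ along $D_j$, let $A=\sum a_jD_j$, and let $s_A$ be the canonical section of $\OO(A)$. Then $h^k$ is a local equation of $A$. Define a metric on $\OO(A)|_D$ by $\|s_A/h^k\|^2(x)=c_x$. It is independent of the choice of $h$, and continuous by \eqref{E:cont}. It is semialgebraic because, on each stratum of $D$, $c_x$ is a Taylor coefficient of $\vp_M$. Extend it to a continuous semialgebraic metric over $X_0$, and put
\[
N=\|s_A\|^2 .
\]

\begin{lem}\label{L:gauge}
The function $N$ is a gauge, and for some $\theta\in(0,1)$,
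\[
|\vp-\vp_M|+\psi^2\lesssim N^{1+\theta},\qquad N(z')^{1/2}\lesssim N(z)^{1/2}+\|z-z'\|.
\]
\end{lem}
\begin{proof}
Locally $N\asymp|y^a|^2$, and $2\mu_j\le2a_j\le\Delta\mu_j$. Curve germs lift to $X$, so \eqref{E:lead} shows that $N$ is a gauge. The bound on $\vp-\vp_M$ follows from $M>\Delta$. By Lemma~\ref{L:psc}(c), $\psi_M$ vanishes to order greater than $a_j$ along $D_j$. This gives the bound on $\psi^2$.

For the last inequality, polarize $\vp_M$ and expand $\vp_M(z,\overline{\pi(\cdot)})$ in local coordinates at $x$. The coefficient of $\bar y^a$ is a polynomial $f_x(z)$. By Step~1 above, $f_x$ is $y^a$ times a unit at $x$. Hence a ball about $0$ is covered by finitely many closed semialgebraic sets, on each of which $N^{1/2}\asymp|f_x|$ for some $x$. Any segment splits into a uniformly bounded number of subsegments, each lying in one of these sets. Since the $f_x$ are Lipschitz, the inequality follows.
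\end{proof}

The next lemma divides out, generically along a subvariety of $D$, the curves on which the leading term is harmonic.

\begin{lem}\label{L:generic}
Let $Z\subset D$ be an irreducible closed subvariety. There exist an affine open set $X'\subset X$ with $Z'=Z\cap X'\neq\varnothing$, a regular function $h$ on $X'$ with $\operatorname{div}h^k=A$, a pair $(Y,H)$ as in Lemma~\ref{L:approx}, a real polynomial $H_0$, and a morphism $g:\C^*\times X'\to\C^m$ with the following properties. The functions $H\circ g$ and $H_0\circ g$ are homogeneous of degree $2k$ in $t$, and for $x\in Z'$,
\[
g(t,x)\in Y,\qquad H(g(t,x))=U_x(t),\qquad H_0(g(t,x))=c_x|t|^{2k}.
\]
\end{lem}
\begin{proof}
Choose $X'$ so that $Z'$ is smooth, $X'$ meets only the $D_j$ that contain $Z$, and their equations $y_j$ are part of a system of \'etale coordinates. Put $h=y^e$, $\MM=\C^*\times Z'$, and $\Phi(t,x)=U_x(t)$. Rescaling $y$ and using Lemma~\ref{L:psc}(b), we see that $\Phi$ is plurisubharmonic on $\MM$. The coefficients of $U_x$ are derivatives of $\vp_M$. So we can write
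\[
\Phi=\sum c_{ij}g_i\bar g_j,\qquad g_i=t^{l_i}g_i'(x),
\]
with $g_i'$ regular on $Z'$, the $g_i$ linearly independent, and $c_{ij}=0$ unless $l_i+l_j=2k$. The kernel of $(c_{ij})$ is graded, so after dividing it out we may assume that $(c_{ij})$ is invertible. Put $H=\sum c_{ij}\xi_i\bar\xi_j$, and let $H_0$ consist of the terms with $l_i=l_j$. Let $Y_0$ be the Zariski closure of $g(\MM)$. Let $\Sigma$ be the set of points of $Y_0$ that lie on a germ of a curve in $Y_0$ along which $H$ is harmonic.

Consider also the quasi-finite map $\iota(t,x)=t^k(s_A/h^k)(x)$ from $\MM$ to the total space of $\OO(A)|_Z$. We have $|\Phi|\lesssim\|\iota\|^2=c_x|t|^{2k}$. Bounded subharmonic functions on an irreducible algebraic curve are constant. Therefore
\begin{equation}\label{E:const}
\text{$\Phi$ is constant on each irreducible algebraic curve on which $\|\iota\|$ is bounded.}
\end{equation}

\step{1}{If $\Phi$ is harmonic along an algebraic curve in $\MM$, then $\|\iota\|$ is bounded on it}
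Parametrize an end of the curve by $(t(s),x(s))$, $s\to0$. Let $Q(\tau,s)$ be the part of $\Phi(\tau t(s),x(s))$ of lowest degree $d\in\mathbb Z$ in $(s,\bar s)$. It is a scaling limit, so it is plurisubharmonic and $Q(1,\cdot)$ is harmonic. By Lemma~\ref{L:mono}, $Q=U(\tau^{e_1}s^{e_2})$ with $U$ not harmonic. So $e_2=0$, that is, $d=0$. Averaging over $|\tau|=1$ shows that $\|\iota\|$ is bounded at this end.

\step{2}{The set $\Sigma$ is not Zariski dense in $Y_0$}
Suppose it is. Choose an irreducible subvariety $\MM_0\subset\MM$ such that $g:\MM_0\to Y_0$ is dominant and generically finite. If $H\circ\gamma$ is harmonic, polarization gives $\sum c_{ij}\gamma_i'(s)\overline{\gamma_j'(s')}=0$. So $\gamma$ lies in an affine subspace $\Lambda$ on which $H$ is pluriharmonic. Cutting the sets $\MM_0\cap g^{-1}(\Lambda)$ by hyperplanes, we find curves along which $\Phi$ is harmonic through a Zariski dense set of points of $\MM_0$. These curves are algebraic, of bounded degree by B\'ezout's theorem.

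By Step~1, their images under $\iota$ have compact closures in $\overline{\iota(\MM_0)}$. Compact curves of bounded degree in a quasi-projective variety form finitely many algebraic families, so one of these families is dominant. Hence some open subset of $\MM_0$ carries a nowhere vanishing holomorphic vector field $\Xi$ tangent to algebraic curves on which $\|\iota\|$ is bounded. By \eqref{E:const},
\[
0=\Xi\Phi=\sum c_{ij}(\Xi g_i)\bar g_j.
\]
The $g_j$ are linearly independent on $\MM_0$, so polarization gives $\Xi g=0$. This contradicts generic finiteness.

\step{3}{Completing the proof}
The set $\Sigma\cup\operatorname{Sing}Y_0$ is invariant under the positive dilations with weights $l_i$. So some weighted homogeneous polynomial $q$ vanishes on it but not on $Y_0$. Then $q\circ g=t^{l}q_0(x)$. Shrink $X'$ so that $q_0$ has no zeros on $Z'$. Append $t^{-l}/q_0$ to $g$, and let $Y$ be the graph of $1/q$ over $Y_0\setminus\{q=0\}$. Finally, extend the $g_i'$ and $1/q_0$ to regular functions on $X'$.
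\end{proof}

\section{The key proposition}\label{S:key}

\begin{prop}\label{P:key}
Fix $B>1$ and a semialgebraic $\chi\in\mathcal C^2(\R)$. Put $S_\delta=\{\delta/B<N<B\delta\}$. There is $C$ such that, for all small $\delta$ and $K=(\log(1/\delta))^C$, some plurisubharmonic function $u$ on $S_\delta$ satisfies
\[
|u-K\vp/\delta-\chi(N/\delta)|\le1 .
\]
If $n=2$, the same holds with a constant $K>0$, and $N\asymp\sum|f_j|^2$ for some polynomials $f_j$.
\end{prop}
\begin{proof}
Call $u$ a {\em $(K,\eps)$-approximant on $O$} if it is plurisubharmonic on $O\cap S_\delta$ and $|u-K\vp/\delta-\chi(N/\delta)|\le\eps$ there. Let $\vp_\delta=\vp^s$ with $s=\delta^{1-1/\Delta}$. By Lemma~\ref{L:psc}(a),
\begin{equation}\label{E:phidelta}
\text{$\vp_\delta$ is plurisubharmonic on $S_\delta$, and }|\vp_\delta-\vp|\lesssim\delta^{1+1/\Delta}\text{ there.}
\end{equation}
By adding a multiple of $\vp_\delta/\delta$, we can raise $K$ to any $K'$ at the cost of an error $O(K'\delta^{1/\Delta})$. This error will always be negligible.

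Since $X$ is the blow-up of an ideal $\mathfrak b$, the sheaf $\mathfrak b\OO_X$ is ample. Given a closed subvariety $Z\subset D$, choose $l$ and tuples of polynomials $\sigma,\tau$ that generate $\mathcal I_Z\mathfrak b^l\OO_X$ and $\mathfrak b^l\OO_X$. Then
\[
d_Z=\|\sigma\|/\|\tau\|
\]
is continuous and semialgebraic on $X$, with zero set $Z$. On $S_\delta$ we have $|\log\|\tau\||\lesssim\log(1/\delta)$. Set $d_\varnothing=1$.

\step{1}{Approximants near the generic part of an irreducible $Z$}
Take the data of Lemma~\ref{L:generic}. Put $Z_1=Z\setminus X'$ and
\[
O(R,C)=\{x\in X_0:d_Z<R^{-C},\ d_{Z_1}>1/R\}.
\]
We claim that for some $C$, all large $R$, and $\delta<R^{-C}$, there is a $(K,1/R)$-approximant on $O(R,C)$ with $K\le R^C$.

The set $Z\cap\{d_{Z_1}\ge1/R\}$ is a compact subset of $Z'$. So Result~\ref{R:sa} has two consequences for a semialgebraic function of $(x,R)$. If it is locally bounded in $x$ near $Z'$, then it is at most $R^C$ on $O(R,C)$ for some $C$. If it tends to $0$ at each point of $Z'$, then for each $j$ it is at most $R^{-j}$ on $O(R,C)$ for some $C$.

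Put $t=h(x)/\delta^{1/2k}$ and $\xi=g(t,x)$; both are holomorphic in $x$. Since $|t|^{2k}=(N/\delta)(|h|^{2k}/N)$, the first consequence gives $C_1\geq1$ with $|t|^{\pm1},\|\xi\|<R^{C_1}$ on $O(R,C_1)\cap S_\delta$. Apply Lemma~\ref{L:approx} to $\chi\circ H_0$, with radius $2R^{C_1}$. We get $K\le R^{C_2}$ and a function $u$ defined within distance $R^{-C_2}$ of $Y$. The functions
\[
\frac{|\vp_M-H(g(h,x))|}{N},\qquad\frac{|N-H_0(g(h,x))|}{N},\qquad \sup_{|t'|^{\pm1}\le R^{C_1}}\dist(g(t',x),Y)
\]
tend to $0$ at each point of $Z'$. So they are at most $R^{-C_2-2}$ on $O(R,C)$ for large $C$. By homogeneity, $H(\xi)=H(g(h,x))/\delta$, and likewise for $H_0$. Also $|\vp-\vp_M|/\delta\lesssim\delta^\theta$. Hence $u(\xi)$ is the required approximant.

\step{2}{Gluing}
Let $d=\|\sigma\|/\|\tau\|$ be bounded, with $\sigma,\tau$ holomorphic, and let $0<\kappa<1/2$. Let $u^*$ and $u_0$ be $(K,\eps)$-approximants on $O\cap\{d<e^3\kappa\}$ and $O\cap\{d>e^{-3}\kappa\}$, respectively. For a constant $c$, put
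\[
u=\max\big\{u^*+\eps\log\|\tau\|,\ u_0+\eps\log(\|\sigma\|/\kappa)\big\}-\eps c .
\]
The first entry is the larger where $d\le e^{-2}\kappa$, and the second where $d\ge e^2\kappa$. So $u$ is plurisubharmonic on $O\cap S_\delta$. It is a $(K,\eps')$-approximant on $O$, with
\begin{equation}\label{E:cost}
\eps'\lesssim\eps\Big(\log(1/\kappa)+\sup_{S_\delta}\big|\log\|\tau\|-c\big|\Big).
\end{equation}

\step{3}{Completing the proof for general $n$}
Put $\ell=\log(1/\delta)$. We prove by Noetherian induction that for each closed subvariety $Z\subset D$ and each $j$, there is $C$ such that an $(\ell^C,\ell^{-j})$-approximant on $\{d_Z<\ell^{-C}\}$ exists for all small $\delta$.

The empty set is trivial. Otherwise let $Z_0$ be an irreducible component of $Z$, and let $Z_1\subsetneq Z_0$ be given by Step~1. Let $Z^*$ be the union of $Z_1$ and the other components of $Z$. By induction there is an approximant $u^*$ with error $\ell^{-j-2}$ on $\{d_{Z^*}<\ell^{-C^*}\}$. Put $\kappa=e^{-3}\ell^{-C^*}$. By Result~\ref{R:sa}, for some $L$,
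\[
d_{Z^*}^L\lesssim d_{Z_1},\qquad (d_{Z_0}d_{Z^*})^L\lesssim d_Z .
\]
Take $R$ to be a large power of $\ell$, and then take $C$ large. Step~1 gives an approximant $u_0$ with error $\ell^{-j-2}$ on $\{d_Z<\ell^{-C},\ d_{Z^*}>e^{-3}\kappa\}$. Raise both values of $K$ to $\ell^C$ and glue, with $d=d_{Z^*}$ and $c=0$. By \eqref{E:cost} the error is $O(\ell^{-j-1})$. This completes the induction.

On $S_\delta$, the function $d_D$ is bounded by a positive power of $\delta$. So the case $Z=D$ proves the first assertion.

\step{4}{Completing the proof for $n=2$}
For $Z=D_j$, the function $\|\iota\|^2$ is the circular mean of $\Phi$, so it is plurisubharmonic. Hence the continuous metric on $\OO(A)|_{D_j}$ is seminegative, and $A\cdot D_j\le0$. By Result~\ref{R:Lip}, there are polynomials $f=(f_1,\dots,f_q)$ that generate $\OO(-A)$ near $D$. Thus $N\asymp\|f\|^2$, and $[f]$ is a morphism from a neighbourhood of $D$ to $\mathbb P^{q-1}$.

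Choose a finite set $T\subset\mathbb P^{q-1}$ that contains the images of the sets $Z_1$ attached to the $D_j$ in Step~1, and the images of those $D_j$ on which $[f]$ is constant. Put $Z^*=D\cap[f]^{-1}(T)$. It contains all crossing points of $D$. For large $l$, let $\tau$ consist of the monomials of degree $l$ in $f$. Let $\sigma$ consist of the products $z_i\tau_j$ and of forms of degree $l$ in $f$ that cut out $T$. Then $d=\|\sigma\|/\|\tau\|$ has zero set $Z^*$. For $c=\frac l2\log\delta$, the supremum in \eqref{E:cost} is now {\em bounded}.

Let $\Gamma$ be a connected component of $Z^*$. As $[f]$ is constant on $\Gamma$, some $f_i$, say $f_1$, is an equation of $A$ near $\Gamma$. At each $x\in\Gamma$ normalize $h$ by $h^k=f_1$. If $Z=D_j\subset\Gamma$, apply \eqref{E:const} to the curves $\{\iota=\text{const}\cdot s_A/f_1\}$. This shows that, with the present normalization, $U_x$ is locally constant on $Z'$. Using \eqref{E:cont} at the remaining points, we see that the germs $U_x(h)$ fit together to a function $\mathcal U$ near $\Gamma$, and that $c_x$ is a constant $c_\Gamma$.

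Let $k_*$ be a common multiple of the integers $k$ that occur. Since $\Gamma$ is connected, there is a single subharmonic, non-harmonic polynomial $U_*$, homogeneous of degree $2k_*$, such that locally off $D$ we have $\mathcal U=U_*(t)$ for some branch $t$ of $f_1^{1/k_*}$. Two such branches differ by a $k_*$-th root of unity that preserves $U_*$. Apply Lemma~\ref{L:approx} with $Y=\C$, $H=U_*$, and the function $\chi(c_\Gamma|\xi|^{2k_*})$. Average the result over these roots of unity. Its value at $\xi=t/\delta^{1/2k_*}$ is then single-valued. Exactly as in Step~1, we obtain a $(K,1/R)$-approximant on $\{d<R^{-C}\}$, with $K\le R^C$, for small $\delta$.

Put $\kappa=e^{-3}R^{-C}$. The sets $D_j\cap\{d\ge e^{-3}\kappa\}$ are compact, pairwise disjoint, and miss the sets $Z_1$. So for small $\delta$, Step~1 gives a $(K,1/R)$-approximant on $\{d>e^{-3}\kappa\}$, with $K$ bounded independently of $\delta$. Raise $K$ to a common constant and glue. The error is $O(R^{-1}\log R)$, which is less than $1$ for a large fixed $R$.
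\end{proof}

\section{The proof of Theorem~\ref{T:main}}\label{S:main}

The gauge was constructed in Section~\ref{S:gauge}.

\step{1}{Optimality}
Let $\rho$ be a local bumping. The function $\rho(0,\gamma(t))$ is subharmonic and vanishes at $0$, so its circular means are nonnegative. It differs from $\rho(-\vp(\gamma(t)),\gamma(t))\le0$ by $O(N(\gamma(t)))$. This proves the first assertion of 1).

The leading part of $\vp\circ\gamma$ is never harmonic. So the defining function \eqref{E:normal} vanishes along a germ $(\gamma_0,\gamma)$ to order $\min(\ord\gamma_0,\ord\vp\circ\gamma)$. It follows that $\Delta=\max_j2a_j/\mu_j$. The maximum is attained by a curve transverse to some $D_j$.

\step{2}{Smooth bumpings on shells}
Put $m(t)=t^2+t^{-2}$. Apply Proposition~\ref{P:key} with $\chi=-m$ on $[1/B,B]$, where $B$ will be chosen in Step~3. With $\beta_\delta=\delta/K$ and $u_\delta=\beta_\delta u$, we have
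\[
\tfrac12\beta_\delta\, m(N/\delta)\le\vp-u_\delta\le\tfrac32\beta_\delta\, m(N/\delta)\qquad\text{on $S_\delta$}.
\]
In Part 3), if the Levi form vanishes at $\zeta$, put $\eps_\delta=\delta^{1/\Delta}$. In all other cases put $\eps_\delta=1$. Let $\tilde u_\delta$ be the convolution of $u_\delta$ with a radial mollifier of radius $r$, where $r^2=c\beta_\delta/\eps_\delta$ and $c=c(B)$ is small.

A translation of length at most $r$ changes $N$ on $S_\delta$ by at most a factor $B_0$ that is independent of $B$. When $\eps_\delta=1$ this follows from Lemma~\ref{L:gauge}. In the other case $\Delta\ge3$ and $\|f\|^2\asymp N\lesssim\|z\|^3$. So $\|df\|\lesssim\eps_\delta$ within distance $r$ of $S_\delta$, and $f$ changes by $o(\sqrt\delta)$.

In both cases $|D^2\vp|\lesssim\eps_\delta$ there. So mollification changes $\vp$ by $O(c\beta_\delta)$, and changes its derivatives by $O(r^2)$. Put $e_\delta=\tilde u_\delta-\vp$ and $S_\delta'=\{B_0\delta/B<N<B\delta/B_0\}$. On $S'_\delta$ we have $|D^ie_\delta|\lesssim\beta_\delta r^{-i}+r^2$ for $i=1,2$. Hence
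\begin{equation}\label{E:shell}
-e_\delta\asymp\beta_\delta\, m(N/\delta),\qquad |De_\delta|^2/\beta_\delta+|D^2e_\delta|\lesssim\eps_\delta .
\end{equation}
The constants in the first estimate are independent of $B$.

For Part 2) we give up one more logarithm to gain regularity. Let $\ell=\log(1/\delta)$, and let $\tilde\vp_\delta$ be the mollification of $\vp_\delta$ at radius $r/\ell$. By \eqref{E:phidelta}, $\tilde\vp_\delta-\vp=O(\beta_\delta/\ell^2)$. Its derivatives of order $i=1,2$ are $O(\delta^{1-i/2+\theta'})$ for some $\theta'>0$. Replace $\tilde u_\delta$ by $\ell^{-1}\tilde u_\delta+(1-\ell^{-1})\tilde\vp_\delta$, and $\beta_\delta$ by $\beta_\delta/\ell$. Then \eqref{E:shell} holds with $\eps_\delta=1/\ell$.

\step{3}{Constructing $G$}
Let $\delta$ run through the small powers of $2$, and put $t=N/\delta$. Since $\beta_\delta/\delta$ is constant or a power of $\log(1/\delta)$, \eqref{E:shell} gives
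\[
\vp-\tilde u_\delta\asymp\beta_N\,(t+t^{-3})\qquad\text{on $S'_\delta$},
\]
with constants independent of $B$. Fix $B$ large. Then near $\partial S_\delta'$, the function $\vp-\tilde u_\delta$ is much larger than $\vp-\tilde u_{\delta'}$, where $\delta'\le N<2\delta'$.

Let $G$ be the regularized maximum \cite[Lemma I.5.18]{De} of the $\tilde u_\delta$, with widths $c'\beta_\delta$ for a small $c'$. No function contributes near the boundary of its domain, and boundedly many are defined at each point. So $G$ is smooth and plurisubharmonic on a punctured neighbourhood of $0$, and $\vp-G\asymp\beta_N$. This is the estimate asserted in 2) and 3). With $G(0)=0$, the function $G$ is continuous, hence plurisubharmonic across $0$.

The difference $G-\vp$ is the regularized maximum of the $e_\delta$. As a function of its entries, that maximum has bounded first derivatives and second derivatives $O(1/\beta_N)$. By \eqref{E:shell}, $D(G-\vp)\to0$ and $|D^2(G-\vp)|\lesssim\eps_N$. This gives the asserted regularity. To extend $G$ to $\C^n$ without changing it near $0$, take its regularized maximum with $C(\|z\|^2-r_0^2)$, for small $r_0$ and large $C$.

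\step{4}{Establishing \eqref{E:gap}}
The substitution $W=w+K_0w^2$ is the device of \cite{FSi}, also used in \cite{Bh}. Write $v=\mi w$. We have $-F\le-\vp+\psi^2+C_1v^2$ and $F^2\le2\vp^2+o(v^2)$. Take $K_0=C_1+2$. The function $s+K_0s^2$ increases near $0$. So by Lemma~\ref{L:gauge}, on $\overline\Omega$ near $0$,
\[
\er W\le-F+K_0F^2-K_0v^2\le-\vp+O(N^{1+\theta})-v^2 .
\]
Since $N^{1+\theta}=o(\vp-G)$, this proves \eqref{E:gap}. At the points of $\overline\Omega\setminus\{0\}$ with $z=0$ and $v=0$, we have $w<0$ and hence $\rho<0$. So $\rho<0$ on $\overline\Omega\setminus\{0\}$ near $0$. \qed

\section{The proof of Theorem~\ref{T:counter}}\label{S:counter}

We start from a polynomial with several partial symmetries, and realize each of them by a chain of rational curves. The construction is suggested by Zariski's example of a nef divisor that is not semiample \cite{Za}, and by gluing relations with infinite equivalence classes, as in \cite{Ko}. Notation in this section is independent of that in Sections~\ref{S:gauge}--\ref{S:main}.

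\step{1}{A polynomial and its partial symmetries}
Let $E=\C\times\C^2\times\C\times\C^3$, with points $\eta=(y,a,f,r)$ and dilations $t\cdot\eta=(ty,ta,t^2f,t^2r)$. Put
\[
\Phi=(|y|^2+\|a\|^2)(\mi y)^2-\tfrac18|y|^4+|a_1|^4+|a_2|^4+|f-ya_2|^2+\|r\|^2 .
\]
It has weight $4$ and no pluriharmonic terms. Write $v=\mi y$. The Levi form of $|y|^2v^2-\frac18|y|^4$ is $3v^2|dy|^2$. That of $|a_j|^2v^2+|a_j|^4$ is at least
\[
4|a_j\,da_j|^2-2|a_j\,da_j||v\,dy|\ge-\tfrac14v^2|dy|^2.
\]
So $\Phi$ is plurisubharmonic.

Let $\mathcal A$ be the vector space of polynomial maps $E\to E$ that commute with dilations. A {\em move} is a pair $(B,B')\in\mathcal A^2$ with $\Phi\circ B=\Phi\circ B'$ and $f\circ B=f\circ B'$. We write it as $B\eta\sim B'\eta$. Define positive numbers by $\alpha=1/20$, $\lambda^4=1+\alpha^2$, and $\beta^2=\alpha^4+\alpha^2/8$. Let $\omega=e^{2\pi i\sqrt2}$. Let $U$ and $V$ range over finite sets that generate dense subgroups of $U(3)$ and $U(2)$. Direct substitution shows that the following are moves, where $b=Va$:
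\begin{align*}
&\text{(M1)}& (y,a,f,r)&\sim(y,a,f,Ur),\\
&\text{(M2)}& (y,a,f,(\sqrt2a_1a_2,f-yb_2,r_3))&\sim(y,b,f,(\sqrt2b_1b_2,f-ya_2,r_3)),\\
&\text{(M3)}& (y,(\alpha y,0),0,(0,0,r_3))&\sim(\lambda y,0,0,(\beta y^2,0,r_3)),\\
&\text{(M4)}& (y,a,f,r)&\sim(y,(\omega a_1,a_2),f,\omega r).
\end{align*}

\step{2}{Gluing along an arrangement of lines}
Suppose there are $J$ moves in this list, and put $\nu=2J+1$ and $m=4\nu+2$. Take affine lines $L_i=\{\ell_i=0\}\subset\C^2$, $1\le i\le\nu$, in general position, with nodes $x_{ij}=L_i\cap L_j$. Let $(B_{2j,2j+1},B_{2j+1,2j})$ be the $j$-th move, and let all other $B_{ij}$ be the identity. Choose polynomial maps $B_i:\C^2\to\mathcal A$ such that $B_i-B_{ij}$ vanishes to order greater than $2m$ at $x_{ij}$. For $\xi=(\xi',\xi'')\in E^2$ put
\[
p_i=\prod_{j\ne i}\ell_j^{2m},\qquad A_i(x,\xi)=B_i(x)\xi'+p_i(x)\xi'',\qquad\Psi_i=\Phi\circ A_i .
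\]
Let $I_i=(\ell_i,\bar\ell_i)$. The difference $\Psi_i-\Psi_j$ vanishes to order at least $2m$ at $x=x_{ij}$, so it lies in $I_i^m+I_j^m$. Hence some polynomial $\Psi_{ij}$ is congruent to $\Psi_i$ modulo $I_i^m$ and to $\Psi_j$ modulo $I_j^m$. By the Nullstellensatz, $1=\sum_{i<j}\chi_{ij}(x)$ with $\chi_{ij}$ divisible by $\prod_{l\ne i,j}\ell_l^m$. Then $\Psi=\er\sum\chi_{ij}\Psi_{ij}$ satisfies
\[
\Psi\equiv\Psi_i\pmod{I_i^m}\qquad\text{for every $i$}.
\]
We do this coefficient by coefficient in $(\xi,\bar\xi)$. Thus each monomial of $\Psi$ has weight $4$ and involves both $\xi$ and $\bar\xi$. In the same way we get a holomorphic polynomial $f_*$ of weight $2$ with $f_*\equiv f\circ A_i\pmod{\ell_i^m}$.

Now homogenize. For $z=(s,X,Z)\in\C\times\C^2\times\C^{14}$, substitute $x=X/s$ and $\xi_j=s^{w_jd-1}Z_j$, where $w_j\in\{1,2\}$ is the weight of $\xi_j$. Put $\hat\ell_i=s\ell_i(X/s)$. For large $d$, the functions $\Psi,\Psi_i$ become homogeneous polynomials of degree $4d$ divisible by $|s|^2$, and $f_*$ becomes a homogeneous polynomial of degree $2d$. The congruences persist with $\hat\ell_i$ in place of $\ell_i$. Put $Q=\prod\hat\ell_i$, $e=2d-\nu>0$, and
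\[
P=\Psi+C|Q|^2\|z\|^{2e}.
\]

We claim that $P$ is plurisubharmonic for large $C$. On the unit sphere, the congruences give
\[
\levi\Psi(V)\ge-C_1\min_i|\hat\ell_i|^{m-2}\|V\|^2\ge-C_1|Q|^4\|V\|^2.
\]
For $V=cz+V'$ with $V'\perp z$, the Levi form of $|Q|^2\|z\|^{2e}$ equals
\[
e|Q|^2\|V'\|^2+|2d\,cQ+\partial Q(V')|^2\gtrsim|Q|^4\|V\|^2 .
\]
This proves the claim.

The mean of $\Phi$ over the dilations with $|t|=1$ is at least $\frac12|ya_2|^2+|f-ya_2|^2\ge\frac13|f|^2$. Use the congruences again, for the $i$ that minimizes $|\hat\ell_i|$. For large $C$, the circular mean $P^0$ of $P$ then satisfies $P^0\gtrsim|f_*|^2$.

\step{3}{Chains of rational curves}
On $\{s\ne0\}$ we use $(s,x,\xi',\xi'')$ as coordinates. Call a rational curve a {\em link} if $P$ and $f_*$ are constant on it. For $x\in L_i$ not a node, put
\[
\gamma_i(x,\xi',\eta)=\big(1,\ x,\ \xi',\ (\eta-B_i(x)\xi')/p_i(x)\big).
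\]
At this point $P=\Phi(\eta)$ and $f_*=f(\eta)$. So we obtain links by moving $x$ along $L_i$, or by moving $\xi'$ along a complex line. If $\eta=B_{ij}\xi'$, the link of the first kind passes through $(1,x_{ij},\xi',0)$.

Fix points $x_i\in L_i$ that are not nodes, and put $\jmath_i(\eta)=\gamma_i(x_i,0,\eta)$. Then four links join $\jmath_i(B_{ij}\xi')$ to $\jmath_j(B_{ji}\xi')$. Varying $s$ alone also gives links over the $L_i$. Since $B_{1j}=B_{j1}=\mathrm{id}$, the affine map $\jmath=\jmath_1$ has the following property:
\begin{equation}\label{E:links}
\begin{gathered}
\text{chains of links join $\jmath(B\eta)$ to $\jmath(B'\eta)$ for each listed move,}\\
\text{and join $t\jmath(\eta)$ to $\jmath(t^d\cdot\eta)$ for $t>0$.}
\end{gathered}
\end{equation}
These links are parametrized by rational functions whose poles lie in a fixed finite set, and whose coefficients are polynomial in $\eta$.

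\step{4}{The domain and its type}
Fix an integer $q>2d$. On $\C^{17}\times\C$ put
\[
\vp(z,\sigma)=P(z)+|f_*(z)-\sigma^q|^2+\|z\|^{2q}.
\]
Choose $c_0>0$ such that $1/(4c_0)$ is a regular value of $\vp$. Let $\Omega$ be the component of $\{\er w+c_0|w|^2+\vp<0\}\subset\C^{19}$ that has $\zeta=0$ in its boundary. It is bounded, smooth and pseudoconvex.

Let $\gamma$ be a curve germ in $\C^{17}$. Apply Lemma~\ref{L:mono} to the part of $P(\tau\gamma(t))$ of lowest degree in $t$. This part is not identically zero at $\tau=1$. Hence
\[
\ord P\circ\gamma\le\ord P^0\circ\gamma\le2\ord f_*\circ\gamma .
\]
Along a germ $(\gamma,\sigma)$, the leading parts of the three summands of $\vp$ have positive circular means. They cannot cancel each other or $\er w$. So the order of $\vp$ is at most $2q\min(\ord\gamma,\ord\sigma)$, with equality on the $\sigma$-axis. Thus $\Delta=2q$.

\step{5}{There is no bumping satisfying \eqref{E:totype}}
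Suppose $\rho$ is one. Then $d\rho(0)=\kappa\,d\er w$ with $\kappa\geq0$. Comparing with the boundary point over $(z,\sigma)$ that has $w$ real, we get
\[
\rho(0,z,\sigma)\le\kappa\vp+o(|\vp|)-c|\sigma|^{2q}.
\]
The function $G_0(z)=\max\{\rho(0,z,\sigma):\sigma^q=f_*(z)\}$ is plurisubharmonic and vanishes at $0$. It is at most $\kappa P-c|f_*|^2+o(\|z\|^{4d})$. Put
\[
G_1=\lim_{\tau\downarrow0}\Big(\sup_{0<t<\tau}t^{-4d}G_0(t\,\cdot)\Big)^*,\qquad G=\frac{G_1+P}{1+\kappa}.
\]
Then $G$ is plurisubharmonic and homogeneous of degree $4d$, $G(0)=0$, and $G\le P-c|f_*|^2$ with a new $c>0$. It is finite everywhere. Otherwise it would be $-\infty$ on a ray, and hence on a complex line through $0$.

On each link $G$ is bounded above, hence constant. Put $h=\Phi-G\circ\jmath$. By \eqref{E:links}, $h$ is invariant under (M1)--(M4) and has weight $4$. It is finite and lower semicontinuous, $h\ge c|f|^2$, and $\Phi-h$ is plurisubharmonic.

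A lower semicontinuous function that is invariant under a dense subgroup of a unitary group is invariant under the whole group. So by (M1), $h$ depends on $r$ only through $\|r\|$. Consider the points with $y=1$, $\|a\|\le\alpha$, $|f|\le2\alpha$, and $\Phi=\phi\ge0$. At such a point,
\[
\|r\|^2=\phi+\tfrac18-|a_1|^4-|a_2|^4-|f-a_2|^2\ge2|a_1a_2|^2+|f-b_2|^2
\]
for every $b=Va$, because $\alpha^4+18\alpha^2<\frac18$. So we can rotate $r$ and apply (M2). Hence at these points $h=k(\|a\|^2,f,\phi)$ for a lower semicontinuous function $k$.

For an integer $L\geq1$ put $\eps=\alpha/\sqrt L$ and $k_j(f)=k(j\eps^2,f,j\eps^4)$, $0\le j\le L$. Keeping the other coordinates fixed, consider the discs
\[
\tau\mapsto a=(\eps\tau,\eps\sqrt j)\qquad\text{and}\qquad \tau\mapsto (a,f)=((\eps\sqrt j,\eps\tau),f+\eps\tau).
\]
On both, $\Phi$ equals its value at the centre plus $\eps^4|\tau|^4$. For $j<L$ and $|f|\le\alpha$, the sub-mean value inequality for $\Phi-h$ gives
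\begin{equation}\label{E:steps}
k_{j+1}(f)\le k_j(f)+\eps^4,\qquad \frac1{2\pi}\int_0^{2\pi}k_{j+1}(f+\eps e^{i\theta})\,d\theta\le k_j(f)+\eps^4 .
\end{equation}
Sum the first inequality at $f=0$ and let $L\to\infty$. We get $k(\alpha^2,0,0)\le k(0,0,0)$. But (M3) and homogeneity give $k(\alpha^2,0,0)=\lambda^4k(0,0,0)$. Hence $k(0,0,0)=0$.

On the other hand, we claim that for $|f|\le2\alpha$,
\[
k_j(f)\ge\tfrac c2\big(|f|^2+(L-j)\eps^2\big)-(L-j)\eps^4 .
\]
If $j=L$ or $|f|\ge\alpha$, this follows from $h\ge c|f|^2$. The other cases follow by descending induction from the second inequality in \eqref{E:steps}. So $k(0,0,0)\ge c\alpha^2/2-\alpha^4/L>0$ for large $L$. This contradiction proves 1).

\step{6}{There is no peak function}
Fix a neighbourhood $\mathcal N$ of $0$, and let $F$ be holomorphic on $\Omega\cap\mathcal N$ with $|F|\le1$. All constants below are independent of $F$. Since $q>2d$, there is $\eps_0>0$ such that, for small $t>0$, the function $F_t(z)=F(0,tz,0)$ is defined on
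\[
\{P+|f_*|^2<-\tfrac1{10},\ \|z\|<t^{-\eps_0}\}.
\]
Consider a link in \eqref{E:links} on which $P<-\frac1{10}$ and $f_*=0$. There $F_t$ is holomorphic and bounded by $1$ outside spherical discs of radius $O(t^\eps)$ about the poles, for some $\eps>0$. By Cauchy's formula, its values at the two ends of a chain of such links differ by $O(t^\eps)$. This is uniform for $\eta$ in compact sets.

For $|\tau|\le2$ put $\eta_1(\tau)=(1,(\alpha\tau,0),0,0)$ and $\eta_2(\tau)=(\lambda,0,0,(\beta\tau,0,0))$. At these points $\Phi<-\frac1{10}$. Let $\phi_i=F_t\circ\jmath\circ\eta_i$. By (M4), $\phi_i(\omega\tau)-\phi_i(\tau)=O(t^\eps)$. Since $|\omega^j-1|\gtrsim1/j$, the $j$-th Taylor coefficient of $\phi_i$ is $O(j2^{-j}t^\eps)$ for $j\ge1$. So $\phi_i(1)-\phi_i(0)=O(t^\eps)$. By (M3), $\phi_1(1)-\phi_2(1)=O(t^\eps)$. Put $z_0=\jmath(\eta_1(0))$. As $\eta_2(0)=\lambda\cdot\eta_1(0)$, the second part of \eqref{E:links} gives
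\[
|F(0,tz_0,0)-F(0,\lambda^{1/d}tz_0,0)|\lesssim t^\eps .
\]
The points $\zeta_j=(0,\lambda^{-j/d}z_0,0)$ lie in $\Omega$ for large $j$ and tend to $\zeta$. Summing a geometric series, we get
\[
|F(\zeta_j)-F(\zeta_l)|\le C\lambda^{-\eps j/d}\qquad(l\ge j).
\]
Thus $(\zeta_j)$ is a Cauchy sequence for the Carath\'eodory distance with no limit in $\Omega$.

Finally, suppose $F$ is continuous on $\overline\Omega\cap\mathcal N$, with $F(\zeta)=1$ and $|F|<1$ elsewhere. Apply the last estimate to $F^L$ and let $l\to\infty$. For one fixed large $j$ and all $L$ we get $|F(\zeta_j)^L-1|\le\frac12$. This is impossible because $|F(\zeta_j)|<1$, which proves 2). \qed

\end{document}
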